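\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.94in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\bL}{\mathbb L}
\newcommand{\bT}{\mathbb T}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\tX}{\widetilde X}
\newcommand{\tS}{\widetilde S}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gr}{\operatorname{gr}}
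\newcommand{\GL}{\operatorname{GL}}
\newcommand{\OB}{\mathcal O\mathbb B_{\mathrm{dR}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\eps}{\varepsilon}

\title{PERFECTOIDNESS OF SHIMURA VARIETIES\\ VIA NORMALIZED TRACES ON SMALL DISCS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a short proof that Shimura varieties are perfectoid at infinite level at $p$. Partofard proved this for proper Shimura varieties with limpid integral models, and Nath for large primes, both by extending Scholze's anticanonical tower. Our argument stays on the generic fiber and needs no integral model, no properness and no condition on $p$. It applies to any de Rham local system with injective Kodaira--Spencer map. Over a small disc, the tower trivializing such a local system agrees to first order with a Kummer tower. We use Tate's normalized traces for these Kummer towers, one radius at a time, to extract approximate $p$-th roots.
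\end{abstract}

\section{Introduction}

Scholze \cite{Sch15} discovered that Shimura varieties of Hodge type are perfectoid at infinite level. He used canonical subgroups to build a perfectoid anticanonical tower near the ordinary locus, and then spread it out using Hecke operators and the Hodge--Tate period map. Shen \cite{She17} and Hansen--Johansson \cite{HJ23} deduced the cases of abelian and pre-abelian type.

The remaining Shimura varieties have no known description as moduli of abelian varieties. For arbitrary Shimura data, He \cite{He26} used Sen theory to show that the completed stalks at infinite level are perfectoid. Two recent papers reach global statements by rebuilding Scholze's argument on integral canonical models \cite{MY26}, with apertures in place of $p$-divisible groups. Partofard \cite{Par26} treats Shimura varieties with a smooth proper limpid model, and Nath \cite{Nat26} treats minimal compactifications for all sufficiently large $p$. Our aim is to give a much shorter proof, in which integral models, Hasse invariants, canonical subgroups and Hecke operators do not appear.

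\begin{theorem}\label{thm:main}
Let $(G,\mathsf X)$ be a Shimura datum and $p$ any prime. Let $E$ be the completion of the reflex field at a place above $p$, and let $C/E$ be complete and algebraically closed. For all compact open subgroups $K^p\subset G(\mathbb A_f^p)$ and $K\subset G(\Qp)$, the diamond
\[
 \varprojlim_{K'\subset K}(\Sh_{K^pK',C}^{\an})^\diamond
\]
is representable by a perfectoid space over $C$.
\end{theorem}

\begin{corollary}
A proper Shimura variety is perfectoid at infinite level at every prime. In particular this holds in the setting of \cite[Theorem 1.1]{Par26}, where $E/\Qp$ is unramified and there is a smooth proper limpid integral canonical model.
\end{corollary}

In the non-proper case Theorem~\ref{thm:main} concerns the open Shimura variety. Unlike \cite{Nat26}, we prove nothing at the boundary. The only fact about Shimura varieties that we use is the description of their Kodaira--Spencer map that follows from \cite{LZ17,DLLZ23}. It allows us to apply the following statement.

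\begin{theorem}\label{thm:general}
Let $S$ be a smooth rigid space over a finite extension $E$ of $\Qp$, and let $\bL$ be a de Rham $\Zp$-local system of rank $N$ on $S$ whose Kodaira--Spencer map is injective at every point. For $C/E$ complete and algebraically closed, the frame torsor $\tS=\underline{\mathrm{Isom}}(\Zp^N,\bL)$ over $S_C$ is a perfectoid space.
\end{theorem}

Rodr\'iguez Camargo conjectured that a $p$-adic Lie torsor is perfectoid exactly when its geometric Sen map is surjective \cite[Conjecture 3.3.5]{RC}. Theorem~\ref{thm:general} is the ``if'' direction for de Rham local systems on smooth spaces. That direction was known on stalks \cite{He26} and for covers of abelian varieties \cite{BCH25}. The other direction is false \cite{QY26}.

\subsection{Proof Strategy}

We work over a small affinoid $X$, with tower $\tX=\varprojlim X_n$. The task is to find an approximate $p$-th root, higher up in the tower, of a given function $F$ on $X_n$.

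\medskip\noindent
\textbf{Means.}
A root of $F$ exists on any affinoid perfectoid space $P$ over $X_n$. Consider the family $P\times D\to X_n$ of tiny discs centered at the points of $P$. Since $F$ is almost constant on each disc, the root is almost constant on the fibers of this map. An averaging operator along the fibers with norm close to $1$, which we call a mean, will therefore carry the root down to the tower. The basic example of a mean is Tate's normalized trace \cite{Tat67} for a Kummer tower.

\medskip\noindent
\textbf{Monodromy along Small Discs.}
On a disc of radius $|p|^m$, the monodromy of $\bL$ agrees modulo $p^{m+\lfloor m/10\rfloor}$ with the Kummer character of the exponential of the Kodaira--Spencer map. This is a first-order computation in the style of Faltings's theory of small representations \cite{Fal05} and of the geometric Sen theory of Pan \cite{Pan22} and Rodr\'iguez Camargo \cite{RC}. It plays the role that Sen's ramification theorem \cite{Sen72} plays for local fields.

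\medskip\noindent
\textbf{Shrinking the Discs.}
As the Kodaira--Spencer map is injective, each disc acquires coordinates whose high $p$-power roots lie in the tower. The normalized trace in these coordinates turns a mean for discs of radius $|p|^m$ into a mean for discs of radius $|p|^{m+1}$, at a cost that decays geometrically in $m$. We thus get uniformly bounded means for arbitrarily small discs. This induction is the new step.

\section{Review of Toric Charts and de Rham Local Systems}

\subsection{Discs and Kummer Characters}

\paragraph{Setup.} Fix $C$ and a generator of $\Zp(1)$. A \textbf{space} is a diamond over $C$, viewed as a v-sheaf on perfectoid spaces over $C$ \cite{Sch17}. We write $\cO$ for the structure sheaf of the v-site. On a smooth rigid space its global sections are the usual analytic functions \cite[Proposition 10.2.3]{SW20}. A \textbf{geometric point} is a map from $\Spa(C',\cO_{C'})$, with $C'/C$ complete and algebraically closed. The norm $\|F\|$ is the supremum over geometric points and, for vectors and matrices, over entries. We use freely that affinoid perfectoid spaces are stable under fiber products, rational subsets, finite \'etale covers and cofiltered limits; see \cite[\S\S6--7]{Sch12} and \cite[\S6]{Sch17}.

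Let $\bT^d=\{|T_1|=\dots=|T_d|=1\}$ be the affinoid torus. For $f\colon Y\to\bT^d$ and $0\le s\le\infty$, let $Y[f^{1/p^s}]\to Y$ be the torsor of $p^s$-th roots of the coordinates of $f$. Put
\[
 D_m=\{v\in\mathbb A^d:|v|\le|p|^m\},\qquad H_n=1+p^nM_N(\Zp).
\]
We regard $D_m$ as a group under addition. A unit $h$ on a connected affinoid over $C'$ has a Kummer character $\kappa(h)\colon\pi_1\to\Zp$, which gives the action of $\pi_1$ on the $p$-power roots of $h$. Since $e^w=(e^{w/p^j})^{p^j}$, we have
\begin{equation}\label{eq:small}
 \kappa(e^w)\equiv0\pmod{p^j}\qquad\text{if }\|w\|\le|p|^{j+2}.
\end{equation}
The operations $e^w$, $\log$ and $\kappa$ are applied to vectors and matrices \emph{entry by entry}. The matrix exponential is written $\exp$.

\begin{proposition}[Cohomology of the torus, {\cite[Lemmas 4.10, 5.5, 5.6]{Sch13}, \cite[Lemma 3.24]{Sch13b}}]\label{prop:torus}
Let $R=\cO_{C'}\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$, let $\pi$ be the fundamental group of $\bT^d_{C'}$, and let $\bar R$ be the ring of functions of norm at most $1$ on its universal profinite \'etale cover. Then $\bar R^\pi=R$. There is an $R$-linear map
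\[
 \HT\colon H^1_{\mathrm{cont}}(\pi,\bar R)\longrightarrow\widehat\Omega^1_{R/\cO_{C'}}
\]
whose kernel is killed by $p^2$, and $\HT(\kappa(h))=d\log h$ for $h\in R^\times$.
\end{proposition}

This is the standard computation: by almost purity, the $H^1$ is almost isomorphic to the sum of $R^d$ and a module killed by $\zeta_p-1$.

\begin{lemma}[Extension of sections along discs]\label{lem:extend}
Let $Q$ be a space and $V\to Q\times D_m$ a finite \'etale map. If a section over $Q\times\{0\}$ extends over the disc above every geometric point of $Q$, then it extends uniquely over $Q\times D_m$.
\end{lemma}
\begin{proof}
Extensions are unique because discs are connected. By v-descent we may therefore assume that $Q$ is strictly totally disconnected. A connected component of $Q$ has the form $\Spa(C',C'^+)$. Finite \'etale covers of the disc above it are finite \'etale algebras over a Tate algebra, and do not depend on $C'^+$. So the extension exists above each component. A component is the limit of its open and closed neighborhoods, so by \cite[Proposition 11.23]{Sch17} the extension spreads to one of these. After shrinking the neighborhood, it agrees with the given section along $0$. These extensions glue.
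\end{proof}

\subsection{The Kodaira--Spencer Map and Adapted Charts}

Recall from \cite[Definition 8.3]{Sch13} that $\bL$ is \textbf{de Rham} if there are a filtered vector bundle $\cV$, with an integrable connection $\nabla$ satisfying Griffiths transversality, and a filtered horizontal isomorphism $\bL\otimes\OB\cong\cV\otimes\OB$. The \textbf{Kodaira--Spencer map} is $\gr\nabla\colon T_S\to\mathcal End(\gr\cV)$.

\begin{theorem}[{\cite[Theorems 1.2 and 3.9]{LZ17}, \cite[Theorems 1.5 and 5.3.1]{DLLZ23}}]\label{thm:DLLZ}
Let $K^pK$ be neat. The $p$-adic local system on $\Sh^{\an}_{K^pK,E}$ attached to a rational representation of $G^{\mathrm{ad}}$ is de Rham. Its filtered connection is algebraic. After extending scalars along an embedding $E\subset\overline{\mathbb Q}_p\cong\mathbb C$ over the reflex field, it is the filtered connection of the variation of Hodge structure attached to the same representation.
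\end{theorem}

We record what the hypothesis of Theorem~\ref{thm:general} means in coordinates.

\begin{definition}[Adapted charts]\label{def:chart}
An \textbf{adapted chart} consists of the following data.
\begin{enumerate}
\item An affinoid $X$ over $C$ and a map $T\colon X\to\bT^d$ which is a composite of rational embeddings and finite \'etale maps.
\item A profinite \'etale $H_{n_0}$-torsor $\tX\to X$, for some $n_0\ge10$. We put $X_n=\tX/H_n$ for $n\ge n_0$.
\item Commuting nilpotent matrices $\Theta_1,\dots,\Theta_d\in M_N(\cO(X))$ and $U\in\GL_N(\cO(\tX[T^{1/p^\infty}]))$ with
\begin{equation}\label{eq:U}
 (k,\gamma)^*U=k^{-1}\,U\exp\Bigl(\sum_i\gamma_i\Theta_i\Bigr)
 \qquad(k\in H_{n_0},\ \gamma\in\Zp^d).
\end{equation}
The matrices $U\Theta_iU^{-1}$ are then $\Zp^d$-invariant, hence defined on $\tX$. For $x\in\tX$ and $v\in\mathbb A^d$ we put $\theta(x)v=\sum_iv_i(U\Theta_iU^{-1})(x)$.
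\item A projection $\ell\colon M_N\to\mathbb A^d$ onto $d$ of the matrix entries, such that $A=\ell\circ\theta$ lies in $\GL_d(\cO(\tX))$.
\end{enumerate}
\end{definition}

By quasicompactness, $U^{\pm1}$, $\theta$ and $A^{\pm1}$ are bounded.

\begin{proposition}[Existence of adapted charts]\label{prop:charts}
In the situation of Theorem~\ref{thm:general}, $\tS$ is covered by open subspaces $\tX$ belonging to adapted charts.
\end{proposition}
\begin{proof}
By \cite[Lemma 5.2]{Sch13} we may assume that $S$ is affinoid, that it has a map $T$ as in (1), and that each $\gr^j\cV$ is free. Let $\Theta_i$ be the matrix of $\gr\nabla$ along $\partial_i=T_i\,\partial/\partial T_i$. These matrices commute, are nilpotent, and are linearly independent at every point.

Over the toric tower $S_{\mathbb C_p}[T^{1/p^\infty}]$ we have $\gr^0\OB=\cO[\xi_1,\dots,\xi_d]$, where $\xi_i=t^{-1}\log([T_i^\flat]/T_i)$ and $t$ is Fontaine's period \cite[Corollary 6.15]{Sch13}. An element $\gamma\in\Zp^d$ sends $\xi_i$ to $\xi_i+\gamma_i$. Trivializing Tate twists by $t$, the comparison isomorphism gives
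\[
 \bL\otimes\cO[\xi]\cong\gr\cV\otimes\cO[\xi],
\]
and the operator $-\partial/\partial\xi_i$ on the left corresponds to $\Theta_i-\partial/\partial\xi_i$ on the right. Taking common kernels, we find that the columns of $\exp(\sum\xi_i\Theta_i)$ form a basis of $\bL\otimes\cO$. Let $U$ be the matrix of this basis in the tautological frame, pulled back to $C$. It satisfies \eqref{eq:U} for all $k\in\GL_N(\Zp)$.

At any point of $\tS$, some $d\times d$ minor of $\theta$ is nonzero. Since $|\tS|=\varprojlim|\tS/H_n|$, this minor is invertible on the preimage $\tX$ of a rational subset $X\subset\tS/H_{n_0}$ containing the image of the point, for some $n_0\ge10$.
\end{proof}

\section{Means and Normalized Traces}

\begin{definition}[Means]
Let $t\colon Z\to Y$ be a map of spaces and let $\eps\ge0$. A \textbf{mean of defect $\eps$} for $t$ is an $\cO_Y$-linear map of v-sheaves $\lambda\colon t_*\cO_Z\to\cO_Y$ such that $\lambda(1)=1$ and
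\[
 |\lambda(F)|\le|p|^{-\eps}\|F\|
\]
for every function $F$ on a geometric fiber of $t$. Given $Y'\to Y$, we say that $t$ has such a mean \textbf{over $Y'$} if its base change to $Y'$ has one.
\end{definition}

To define a mean it suffices to give maps $\cO(Z\times_YQ)\to\cO(Q)$ functorially in affinoid perfectoid $Q\to Y$. Three properties follow at once from the definition.
\begin{enumerate}
\item[(M1)] Means are stable under base change.
\item[(M2)] Means can be composed, and their defects add.
\item[(M3)] If a composite $Z\to Z'\to Y$ has a mean of defect $\eps$, then so does $Z'\to Y$.
\end{enumerate}

\begin{lemma}[Means preserve approximate roots]\label{lem:roots}
Let $\lambda$ be a mean of defect $1/(2p)$ for $t\colon Z\to Y$. If $F\in\cO(Y)$ and $F_1\in\cO(Z)$ satisfy $\|F\|\le1$ and $\|F_1^p-t^*F\|\le|p|$, then $\|\lambda(F_1)^p-F\|\le|p|^{1/2}$.
\end{lemma}
\begin{proof}
At a geometric point $y$ choose $a$ with $a^p=F(y)$. On the fiber, $(F_1-a)^p\equiv F_1^p-a^p\equiv0$ modulo $p$, so $\|F_1-a\|\le|p|^{1/p}$ there. Hence $|\lambda(F_1)(y)-a|\le|p|^{1/(2p)}$. Now take $p$-th powers.
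\end{proof}

The next lemma is a familiar form of almost purity.

\begin{lemma}[Perfectoid torsors]\label{lem:torsor}
Let $Z\to Y$ be a $\Delta$-torsor with $Z$ affinoid perfectoid. Suppose either that $\Delta$ is finite, or that $\Delta=H_n$ and $Y$ is affinoid perfectoid. Then $Z\to Y$ has a mean of defect $\eps$ for every $\eps>0$.
\end{lemma}
\begin{proof}
We may assume that $\eps<1$ is rational. Let $\Delta$ be finite, and put $\cR=\cO(Z)$ and $\Tr=\sum_{\delta\in\Delta}\delta$. Some $b\in\cR^\flat$ has trace $1$. Otherwise $\Tr(\cR^\flat)$ is a proper ideal of $(\cR^\flat)^\Delta$. By integrality it then lies in a maximal ideal of $\cR^\flat$, and so vanishes at a geometric point. The $\Delta$-translates of that point are distinct, so this contradicts the linear independence of characters.

Replacing $b$ by a high $p$-power root, we get $\Tr(b)=1$ and $\|b^\sharp\|\le|p|^{-\eps}$. As $\sharp$ is additive modulo $p$ on the unit ball, $\|\Tr(b^\sharp)-1\|\le|p|^{1-\eps}<1$. Take $\lambda(F)=\Tr(b^\sharp F)/\Tr(b^\sharp)$.

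If $\Delta=H_n$, put $Z_i=Z/H_{n+i}$ and choose means $\lambda_i$ of defect $\eps/2^i$ for $Z_i\to Z_{i-1}$. For affinoid perfectoid $Q\to Y$, the maps $\lambda_1\cdots\lambda_i$ on $\cO(Z_i\times_YQ)$ are compatible and have norm at most $|p|^{-\eps}$. They extend by continuity to the completed union, which is $\cO(Z\times_YQ)$.
\end{proof}

\begin{lemma}[Tate's trace is a mean]\label{lem:tate}
Let $u\ge0$ be an integer, let $r=|p|^{1/p^u}$, and let $B\subset\bT^d$ be the subgroup $\{|b-1|\le r\}$. Then the multiplication map
\[
 \tau\colon\bT^d[T^{1/p^\infty}]\times B\longrightarrow\bT^d,\qquad(z,b)\longmapsto bz,
\]
has a mean of defect $dp^{-u}$.
\end{lemma}
\begin{proof}
By (M1) and (M2) we may assume $d=1$. Let $Q$ be affinoid perfectoid, with a map $g\colon Q\to\bT^1$. The pullback of $\tau$ to $Q$ is the rational subset $\{|z-g|\le r\}$ of $Q\times\bT^1[T^{1/p^\infty}]$. The finite sums $F=\sum_{\alpha\in\mathbb Z[1/p]}c_\alpha z^\alpha$ with $c_\alpha\in\cO(Q)$ are dense in its ring of functions. Put
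\[
 \lambda(F)=\sum_{\alpha\in\mathbb Z}c_\alpha g^\alpha .
\]
It suffices to prove $|\lambda(F)|\le r^{-1}\|F\|$ when $Q$ is a geometric point. This bound shows that $\lambda$ is well defined and extends by continuity.

Choose $n$ such that $F$ is a Laurent polynomial in $z^{1/p^n}$, and write $z^{1/p^n}=g^{1/p^n}y$. Since $y^{p^n}-1\equiv(y-1)^{p^n}$ modulo $p$ and $r\ge|p|$, the variable $y$ ranges over the disc $|y-1|\le r^{1/p^n}$. This disc contains all roots of $y^{p^n}-1$. Weierstrass division of $F$ by $y^{p^n}-1$ therefore leaves a remainder
\[
 \Phi(y)=\sum_{j<p^n}a_j(y-1)^j\qquad\text{with}\qquad|a_j|\,r^{j/p^n}\le\|F\|.
\]
The constant term $\Phi(0)$ of this remainder is $\lambda(F)$. Hence $|\lambda(F)|\le\max_j|a_j|\le r^{-1}\|F\|$.
\end{proof}

\begin{proposition}[Means for families of discs]\label{prop:flow}
Let $a\ge2$. Suppose that $D_a$ acts on a space $W$, and that $f\colon W\to\bT^d$ satisfies $f(v\cdot w)=e^vf(w)$. Suppose that $W[f^{1/p^\infty}]$ is affinoid perfectoid, and let $P$ be an $H_n$-torsor over it. Then for every integer $u\ge0$, the action map
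\[
 P\times D_a\longrightarrow W\times D_a\longrightarrow W
\]
has a mean of defect $(d+1)p^{-u}$ over $W[f^{1/p^{a+u}}]$.
\end{proposition}
\begin{proof}
Put $W'=W[f^{1/p^{a+u}}]$, let $g\colon W'\to\bT^d$ be the tautological root, and let $B$ be as in Lemma~\ref{lem:tate}. For $b\in B$ we have $|b^{p^u}-1|\le|p|$, so $b^{p^{a+u}}=e^{v(b)}$ for a unique $v(b)\in D_a$. Thus $B$ acts on $W'$ by $b\cdot(w,g)=(v(b)\cdot w,\,bg)$.

The map $g$ is $B$-equivariant, and $W'[g^{1/p^\infty}]=W[f^{1/p^\infty}]$. So the action map $W[f^{1/p^\infty}]\times B\to W'$ is the base change of $\tau$ along $g$. By Lemmas~\ref{lem:torsor} and~\ref{lem:tate}, the action map $P\times B\to W'$ has a mean of defect $p^{-u}+dp^{-u}$. It factors through $(P\times D_a)\times_WW'$, and we conclude by (M3).
\end{proof}

\section{Monodromy along Small Discs}

\paragraph{Setup.} In this section and the next we fix an adapted chart. The commuting derivations $\partial_i=T_i\,\partial/\partial T_i$ of $\cO(X)$ are bounded. For large $m$, the Taylor series
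\begin{equation}\label{eq:taylor}
 F(v\cdot x)=\sum_{j\in\mathbb N^d}\frac{v^j}{j!}\,(\partial^jF)(x)
\end{equation}
therefore defines an action of $D_m$ on $X$, with $T(v\cdot x)=e^vT(x)$. The same holds for any finite \'etale cover of $X$, with a bound on $m$ depending on the cover. Lifts of the action to finite \'etale covers are unique, hence compatible with each other.

For a geometric point $x\in\tX(C')$, pulling back $\tX$ along $v\mapsto v\cdot x$ gives a monodromy representation
\[
 \rho_x\colon\pi_1(D_{m,C'},0)\longrightarrow H_{n_0}.
\]
Suppose that $\rho_x\equiv1\pmod{p^n}$ on $D_m$. Then $(\rho_x-1)/p^n$ is a homomorphism modulo $p^n$. Tate algebras are factorial, so Kummer theory gives a matrix $h$ whose entries are units on $D_m$, equal to $1$ at the origin, with
\begin{equation}\label{eq:kummer}
 \rho_x\equiv1+p^n\kappa(h)\pmod{p^{2n}}.
\end{equation}
The entries of $h$ have norm $1$. Writing $h_1$ for the linear part of $h$, we get for every $b\ge2$
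\begin{equation}\label{eq:cauchy}
 \|\log h\|\le|p|^b\quad\text{and}\quad\|\log h-h_1\|\le|p|^{2b-1}\qquad\text{on }D_{m+b}.
\end{equation}

\begin{lemma}[A first bound on the monodromy]\label{lem:crude}
There is an integer $c_0\geq 0$ such that $\rho_x\equiv1\pmod{p^n}$ on $D_m$ for all $x$, whenever $m\ge 6n/5+c_0$.
\end{lemma}
\begin{proof}
If $n\ge10$ and $\rho_x\equiv1\pmod{p^n}$ on $D_m$, then \eqref{eq:small}, \eqref{eq:kummer} and \eqref{eq:cauchy} give $\rho_x\equiv1\pmod{p^{n+10}}$ on $D_{m+12}$. Iterate, starting from $n=n_0$ and any $m$ for which $D_m$ acts on $X$.
\end{proof}

\begin{proposition}[Linearization of the monodromy]\label{prop:linear}
For all sufficiently large $m$ and all geometric points $x$ of $\tX$,
\[
 \rho_x\equiv1+\kappa\bigl(e^{\theta(x)v}\bigr)\pmod{p^{\,m+\lfloor m/10\rfloor}}\qquad\text{on }D_m.
\]
\end{proposition}
\begin{proof}
We write $O(p^j)$ for a quantity of norm at most $M|p|^j$, where $M$ depends only on the adapted chart. Put
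\[
 n=\lfloor5m/8\rfloor,\qquad m_1=\lceil3m/4\rceil+c_0,\qquad b=m-m_1.
\]
By Lemma~\ref{lem:crude} we may choose $h$ as in \eqref{eq:kummer} on $D_{m_1}$. We first show that
\begin{equation}\label{eq:derivative}
 p^nh_1=\theta(x)v+O(p^{2n})\qquad\text{on }D_{m_1}.
\end{equation}

Write $v=p^{m_1}y$ and restrict to the torus $\{|1+y_i|=1\}\subset D_{m_1}$, which contains the origin. We use the notation of Proposition~\ref{prop:torus} for this torus. Map its universal cover to $\tX[T^{1/p^\infty}]$, sending the base point to a point above $x$, and pull back $U$ and the $\Theta_i$. Since $T_i=T_i(x)e^{v_i}$ on the disc, \eqref{eq:U} gives
\[
 \sigma U=\rho_x(\sigma)^{-1}\,U\exp\Bigl(\sum_i\kappa(e^{v_i})(\sigma)\,\Theta_i\Bigr)\qquad(\sigma\in\pi).
\]
Both $\rho_x-1$ and $\kappa(e^{v_i})$ are $O(p^n)$, so $\sigma U-U=O(p^n)$. The torsion in $H^1_{\mathrm{cont}}(\pi,\bar R)$ is killed by $p^2$ and $\bar R^\pi=R$, so $U=U_0+O(p^n)$ with $U_0\in M_N(R[1/p])$. Expanding to first order, we obtain
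\[
 \sigma U-U=-p^n\kappa(h)(\sigma)\,U_0+U_0\sum_i\kappa(e^{v_i})(\sigma)\,\Theta_i+O(p^{2n}).
\]
The left side is a coboundary and the explicit terms on the right are cocycles, so the error term is a cocycle too. Applying $\HT$, and measuring differentials in the basis $dy_i$, we get
\[
 p^n(d\log h)\,U_0=U_0\sum_i\Theta_i\,dv_i+O(p^{2n}).
\]
Evaluate at the origin. Since $p^nd\log h$ and $dv_i$ are $O(p^n)$, we may replace $U_0$ by the value of $U$ at the base point. Multiplying on the right by the inverse of that value gives \eqref{eq:derivative}.

For large $m$ we have $n\ge2b$ and $b\ge2$. So \eqref{eq:cauchy} and \eqref{eq:derivative} give
\[
 p^n\log h=\theta(x)v+O(p^{n+2b})\qquad\text{on }D_m=D_{m_1+b}.
\]
The difference between $n+2b$ and $9m/8$ is bounded, and $2n\ge n+2b$. The proposition now follows from \eqref{eq:small} and \eqref{eq:kummer}.
\end{proof}

Fix an integer $c\ge2$ with $\|\theta\|\le|p|^{2-c}$ and $\|A^{-1}\|\le|p|^{-c}$, and put $Y_m=X_{m-c}$.

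\begin{corollary}[Coordinates with roots in the tower]\label{cor:roots}
The following hold for all sufficiently large $m$.
\begin{enumerate}
\item The action of $D_m$ on $X$ lifts to $Y_m$.
\item Let $P\to\tX$ be a map of spaces and put $Z=P\times D_m$. Define
\[
 Z\to Y_m,\quad(z,v)\mapsto v\cdot z,\qquad\text{and}\qquad f\colon Z\to\bT^d,\quad(z,v)\mapsto e^{A(z)v}.
\]
Then $Z\times_{Y_m}X_{2m}\to Z$ factors through $Z[f^{1/p^j}]$, where $j=m+\lfloor m/10\rfloor$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:linear} and \eqref{eq:small}, $\rho_x\equiv1\pmod{p^{m-c}}$ on $D_m$. Lemma~\ref{lem:extend} therefore lifts $Y_m\times D_m\to X$ uniquely to a map into $Y_m$ which is the identity along $0$. By uniqueness, this lift is an action. This proves (1).

For large $m$ we have $2(m-c)\ge j$, so $k\mapsto\ell(k-1)$ is a homomorphism $H_{m-c}/H_{2m}\to(\mathbb Z/p^j)^d$. Push out the torsor $Z\times_{Y_m}X_{2m}$ along it to get a $(\mathbb Z/p^j)^d$-torsor $V\to Z$. Over $P\times\{0\}$, the map $P\to\tX$ trivializes $V$, and the root $1$ trivializes $Z[f^{1/p^j}]$. By Proposition~\ref{prop:linear}, the two torsors have the same monodromy on the disc above each geometric point of $P$. Lemma~\ref{lem:extend}, applied to the finite \'etale space of isomorphisms between them, shows that they are isomorphic. This proves (2).
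\end{proof}

\section{Shrinking the Discs and Local Perfectoidness}

\begin{proposition}[Uniform means at all radii]\label{prop:induction}
Let $\eps>0$. There are integers $s$ and $m_0$ with the following property, where $X'_n=X_n[T^{1/p^s}]$. For every $m\ge m_0$ there is an affinoid perfectoid space $P_m$ with a map to $\tX$ such that
\[
 t_m\colon P_m\times D_m\longrightarrow Y_m,\qquad(z,v)\longmapsto v\cdot z,
\]
has a mean of defect $\eps$ over $X'_{2m}$.
\end{proposition}
\begin{proof}
Put $u_m=\lfloor m/10\rfloor-c-1$. Choose $m_0$ so large that Corollary~\ref{cor:roots} holds for $m\ge m_0$, that $u_{m_0}\ge0$, and that
\begin{equation}\label{eq:budget}
 (d+1)\Bigl(p^{-m_0}+\sum_{m\ge m_0}p^{-u_m}\Bigr)\le\eps.
\end{equation}
Put $s=2m_0$ and $P_{m_0}=\tX[T^{1/p^\infty}]$. Proposition~\ref{prop:flow}, with $W=Y_{m_0}$, $f=T$ and $a=u=m_0$, shows that $t_{m_0}$ has a mean of defect $(d+1)p^{-m_0}$ over $X'_{2m_0}$. By \eqref{eq:budget}, it now suffices to pass from $m$ to $m+1$ while increasing the defect by $(d+1)p^{-u_m}$.

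Put $Z=P_m\times D_m$ and $f(z,v)=e^{A(z)v}$. The map $(z,v)\mapsto(z,f)$ identifies $Z$ with the subset
\[
 \bigl\{|f-1|\le|p|^2,\ \ |A(z)^{-1}\log f|\le|p|^m\bigr\}\subset P_m\times\bT^d.
\]
Hence $Z[f^{1/p^\infty}]$ is a rational subset of $P_m\times\bT^d[T^{1/p^\infty}]$, and is affinoid perfectoid. Define
\[
 W=Z\times_{Y_m}Y_{m+1},\qquad P_{m+1}=Z[f^{1/p^\infty}]\times_{Y_m}\tX,
\]
and map $P_{m+1}$ to $\tX$ by the second projection. Then $W[f^{1/p^\infty}]$ is affinoid perfectoid, and so is the $H_{m+1-c}$-torsor $P_{m+1}$ over it. The group $D_{m+1}$ acts on $W$ by
\[
 v'\cdot(z,v,y)=(z,\ v+v',\ v'\cdot y).
\]
The map $t_{m+1}$ is the composite of the action map $\alpha\colon P_{m+1}\times D_{m+1}\to W$ and the projection $W\to Y_{m+1}$.

Put $a=m+1+c$, and let $w\in D_a$ act on $W$ through $v'=A(z)^{-1}w\in D_{m+1}$. This action multiplies $f$ by $e^w$, and its action map $P_{m+1}\times D_a\to W$ factors through $\alpha$. By Proposition~\ref{prop:flow} and (M3), $\alpha$ has a mean of defect $(d+1)p^{-u_m}$ over $W[f^{1/p^{a+u_m}}]$. Now $a+u_m=m+\lfloor m/10\rfloor$. So Corollary~\ref{cor:roots}(2) and (M1) show that $\alpha$ also has such a mean over
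\[
 W\times_{Y_{m+1}}X'_{2m+2}=Z\times_{Y_m}X'_{2m+2}.
\]
The base change of $t_{m+1}$ to $X'_{2m+2}$ is the composite
\[
 (P_{m+1}\times D_{m+1})\times_{Y_{m+1}}X'_{2m+2}\longrightarrow Z\times_{Y_m}X'_{2m+2}\longrightarrow X'_{2m+2}.
\]
We have just found a mean for the first arrow. The second arrow is a base change of $t_m$, and has a mean by induction. We conclude by (M2).
\end{proof}

\begin{lemma}[Criterion for perfectoidness]\label{lem:criterion}
Let $(V_n)$ be a tower of finite \'etale surjections of smooth affinoids over $C$, and let $\cR$ be the completion of $\bigcup_n\cO(V_n)$ for the supremum norm. Suppose that for all $n$ and all $F\in\cO(V_n)$ with $\|F\|\le1$ there is $F_1\in\cR$ with $\|F_1^p-F\|\le|p|^{1/2}$. Then $\varprojlim V_n$ is the affinoid perfectoid space $\Spa(\cR,\cR^\circ)$.
\end{lemma}
\begin{proof}
The norm on $\cR$ is power-multiplicative, so $\cR$ is uniform and $\cR^\circ$ is its unit ball. By hypothesis, Frobenius is surjective on $\cR^\circ/p^{1/2}$. Thus $\cR$ is perfectoid \cite[Definition 3.1 and Remark 3.2]{Sch17}. Compatible maps from the $\cO(V_n)$ to a perfectoid algebra do not increase supremum norms, so they extend uniquely to $\cR$. This identifies the limit.
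\end{proof}

\begin{theorem}[Perfectoidness of adapted charts]\label{thm:local}
For every adapted chart, $\tX$ is affinoid perfectoid.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:induction} with $\eps=1/(2p)$. We first show that $\tX'=\varprojlim X'_n$ is affinoid perfectoid. Let $F\in\cO(X'_n)$ with $\|F\|\le1$. By \eqref{eq:taylor} we can choose $m\ge\max(m_0,n+c)$ such that $D_m$ acts on $X'_n$ and
\[
 |F(v\cdot x)-F(x)|\le|p|\qquad(v\in D_m,\ x\in X'_n).
\]
Then $D_m$ acts on $Y'_m=Y_m\times_{X_n}X'_n=X'_{m-c}$. So the base change of $t_m$ to $Y'_m$ is the action map
\[
 t'\colon P'\times D_m\longrightarrow Y'_m,\qquad\text{where }P'=P_m\times_{Y_m}Y'_m.
\]
As $P'$ is affinoid perfectoid, there is $F_1\in\cO(P')$ with $\|F_1^p-F\|\le|p|$. Regard $F_1$ as a function on $P'\times D_m$ through the first projection. By the choice of $m$, we have $\|F_1^p-t'^*F\|\le|p|$. The map $t'$ has a mean $\lambda$ of defect $1/(2p)$ over $X'_{2m}$, and Lemma~\ref{lem:roots} gives
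\[
 \lambda(F_1)\in\cO(X'_{2m}),\qquad\|\lambda(F_1)^p-F\|\le|p|^{1/2}.
\]
By Lemma~\ref{lem:criterion}, $\tX'$ is affinoid perfectoid, and $\cO(\tX')$ is the completion of $\bigcup_n\cO(X'_n)$.

It remains to descend along $\tX'\to\tX$, which is a torsor under $\Delta=(\mathbb Z/p^s)^d$. Such descent is known \cite[\S3.3]{KL16}, and here it is immediate. Averaging over $\Delta$ shows that $\cO(\tX)=\cO(\tX')^\Delta$ is the completion of $\bigcup_n\cO(X_n)$. A function on $X_n$ of norm at most $1$ has a $p$-th root modulo $p$ on $\tX'$. By Lemmas~\ref{lem:torsor} and~\ref{lem:roots}, it has a $p$-th root modulo $p^{1/2}$ in $\cO(\tX)$. Apply Lemma~\ref{lem:criterion} once more.
\end{proof}

\section{Passage to Full Level}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Proposition~\ref{prop:charts} and Theorem~\ref{thm:local}, the diamond $\tS$ is covered by open subspaces which are affinoid perfectoid. It is therefore a perfectoid space.
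\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Shrinking $K$ does not change the limit, so we may assume that $K^pK$ is neat. Put $S=\Sh^{\an}_{K^pK,E}$ and $\mathfrak g=\operatorname{Lie}G^{\mathrm{ad}}$. Let $\bL$ be the local system on $S$ attached to a $K$-stable lattice $\Lambda\subset\mathfrak g_{\Qp}$.

By Theorem~\ref{thm:DLLZ}, $\bL$ is de Rham and its Kodaira--Spencer map can be computed over $\mathbb C$. At a point of $\mathsf X$ the tangent space is $\mathfrak g^{-1,1}$, and the Kodaira--Spencer map is the adjoint action of $\mathfrak g^{-1,1}$ on $\gr\mathfrak g_{\mathbb C}\cong\mathfrak g_{\mathbb C}$. It is injective because $\mathfrak g$ has trivial center. So the frame torsor $\tS$ is perfectoid, by Theorem~\ref{thm:general}.

Fix a basis of $\Lambda$. Choose a decreasing cofinal sequence of open subgroups $K_n\subset K$ such that $K_n$ acts trivially on $\Lambda/p^n\Lambda$. The tautological trivializations of $\bL/p^n$ give compatible finite \'etale maps $\Sh^{\an}_{K^pK_n,C}\to\tS/H_n$, and
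\[
 \varprojlim_{K'\subset K}(\Sh^{\an}_{K^pK',C})^\diamond
 =\varprojlim_n\ \tS\times_{\tS/H_n}(\Sh^{\an}_{K^pK_n,C})^\diamond .
\]
The right side is a limit of spaces finite \'etale over $\tS$. Over each affinoid perfectoid open subspace of $\tS$ it is therefore affinoid perfectoid, which proves the theorem.
\end{proof}

\end{document}
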